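\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{On the Pseudo-Weight of Parity-Check Matrices and Explicit Euclidean Sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On the Gaussian channel, the role of the stopping distance of a parity-check matrix $H$ is taken over by its minimum pseudo-weight $w(H)$. Koetter and Vontobel found that $w(H)$ is sublinear in the length $n$ for regular LDPC matrices. We determine how large it can be for arbitrary matrices: for every fixed $0<\gamma<1$, the maximum of $w(H)$ over all binary matrices with $\gamma n$ rows and $n$ columns is $\Theta(n/\log n)$. Hence an asymptotically good code, whatever its rate, needs $n-O(n/\log n)$ parity checks before its pseudo-weight can reach its minimum distance. Likewise, the smallest error probability of linear programming decoding with $\gamma n$ checks is $\exp(-\Theta(n/\log n))$ at high signal-to-noise ratios. We then construct in deterministic polynomial time, for all $m<n$, a matrix with at most $m$ rows and $w(H)\ge m/(\log n)^{O(1)}$. The real null spaces of these matrices include explicit subspaces of $\ell_1^n$ of dimension $(1-o(1))n$ and distortion $(\log n)^{O(1)}$. This improves on the distortion $(\log n)^{O(\log\log\log n)}$ of Guruswami, Lee, and Razborov. Finally, we obtain explicit compressed sensing matrices with $k(\log n)^{O(1)}$ rows and the $\ell_2/\ell_1$ recovery guarantee for sparsity $k$.
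\end{abstract}

\begin{IEEEkeywords}
compressed sensing, dispersers, Euclidean sections, linear programming decoding, pseudocodewords, stopping redundancy.
\end{IEEEkeywords}

\section{Introduction}

\IEEEPARstart{I}{terative} decoding on the erasure channel fails exactly when the erased positions contain a nonempty stopping set~\cite{DPTRU}. The size $s(H)$ of the smallest such set depends on the parity-check matrix $H$, and not only on the code. Schwartz and Vardy~\cite{SV} therefore asked how many rows $H$ must have for $s(H)$ to equal the minimum distance, and called this number the \emph{stopping redundancy}. They also asked what becomes of their theory on other channels, where stopping sets give way to \emph{pseudocodewords}.

For the Gaussian channel, the counterpart of $s(H)$ is the \emph{minimum pseudo-weight} $w(H)$, introduced in~\cite{Wiberg,FKKR}. Its square root is the distance from the transmitted signal to the nearest point at which the linear programming (LP) decoder of~\cite{FWK} fails. The counterpart of the stopping redundancy was studied by Zumbr\"agel, Skachek, and Flanagan~\cite{ZSF}, who showed that it is infinite for most codes.

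The Gaussian channel behaves differently from the erasure channel even for LDPC codes. For every $\gamma>0$, there are matrices with $\gamma n$ rows and $n$ columns whose stopping distance is linear in $n$ \cite{OVZ}. The same holds for the pseudo-weight on the binary symmetric channel~\cite{FMSSW}. In contrast, Koetter and Vontobel~\cite{KV,VK} proved that a regular matrix with fixed column weight $j$ and row weight $l$, where $3\le j<l$, has $w(H)=O(n^\beta)$ for some $\beta=\beta(j,l)<1$. They remark that similar methods apply to irregular LDPC codes. However, $\beta$ tends to $1$ as the weights grow in a fixed ratio, so their bound leaves open whether denser matrices can do as well as on the other two channels. In the opposite direction, the bounds derived from the girth (see~\cite{KSR}) give only a fixed power of $n$ smaller than one. Thus let $W(m,n)$ denote the largest value of $w(H)$ over all binary matrices with $n$ columns and at most $m$ rows. We prove that
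\begin{equation}\label{main}
W(\gamma n,n)\,=\,\Theta(n/\log n)\qquad\text{for all fixed } 0<\gamma<1 .
\end{equation}

Section~II contains the upper bound in \eqref{main}. It holds for every matrix, with no assumption on its weights or its rank (Theorem~\ref{upper}). It implies that a good code needs almost $n$ checks on the Gaussian channel, even when its conventional redundancy is a tiny fraction of $n$ (Corollary~\ref{redundancy}).

In Section~III, we prove the lower bound in \eqref{main}, using random matrices whose row weights are spread over $\Theta(\log n)$ scales (Theorem~\ref{lower}). In Section~IV, we convert both bounds into bounds on the error probability of LP decoding.

In Section~V, we give a deterministic construction, which shows that $w(H)\ge m/(\log n)^{O(1)}$ can be achieved explicitly for every number of rows $m<n$ (Theorem~\ref{explicit}).

In Section~VI, we regard the same matrices over the reals. Kashin~\cite{Kashin} and Figiel, Lindenstrauss, and Milman~\cite{FLM} showed in 1977 that $\R^n$ has subspaces of proportional dimension on which $\|v\|_1$ and $\sqrt n\,\|v\|_2$ agree up to a constant factor, called the distortion. Their proofs are probabilistic, and finding such \emph{Euclidean sections} explicitly is a long-standing problem. To our knowledge, the smallest distortion achieved explicitly in proportional dimension is $(\log n)^{O(\log\log\log n)}$, due to Guruswami, Lee, and Razborov~\cite{GLR}. We obtain distortion $(\log n)^{O(1)}$. More generally, we come within a polylogarithmic factor of the optimal distortion in every codimension (Theorem~\ref{sections}). The application to compressed sensing is Corollary~\ref{sensing}.

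Section~VII describes what our methods leave open.

\section{General Bounds}

We first fix the definitions, following~\cite{VK,ZSF}. Write $[n]=\{1,2,\ldots,n\}$ and $\log=\log_2$. We identify each row of a binary matrix $H$ with its support $h\subseteq[n]$. The rows may be linearly dependent.

\begin{definition}
The \emph{fundamental cone} $\K(H)$ is the set of all $x\in\R^n$ with nonnegative entries such that
\begin{equation}\label{cone}
x_i\,\le\sum_{j\in h\setminus\{i\}}x_j\qquad\text{for every row $h$ and all $i\in h$.}
\end{equation}
Its elements are the \emph{pseudocodewords} of $H$. The \emph{pseudo-weight} of a nonzero $x\in\K(H)$ is $w(x)=\|x\|_1^2/\|x\|_2^2$, and $w(H)$ is the minimum of $w(x)$ over all such $x$.
\end{definition}

A vector with entries $0$ and $1$ satisfies \eqref{cone} if and only if its support is a stopping set. Hence $w(H)\le s(H)\le d(\C)$, where $d(\C)$ is the minimum distance of the code $\C$ defined by $H$. Note also that $w(x)\le n$ by the Cauchy--Schwarz inequality.

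\begin{definition}
The \emph{Gaussian pseudo-redundancy} $\rho_G(\C)$ of a binary linear code $\C$ is the least number of rows in a parity-check matrix $H$ for $\C$ with $w(H)=d(\C)$. It is infinite if there is no such matrix.
\end{definition}

The next lemma lists three sources of pseudocodewords. The first was observed by Dimakis, Smarandache, and Vontobel~\cite{DSV}. The second extends the fact that a union of stopping sets is a stopping set. Absolute values and maxima of vectors are taken entry by entry.

\begin{lemma}\label{closure}
Let $H$ be a binary matrix with $n$ columns.
\begin{itemize}
\item[(a)] If $v\in\R^n$ and $Hv=0$ over $\R$, then $|v|\in\K(H)$.
\item[(b)] If $x,y\in\K(H)$, then $\max\{x,y\}\in\K(H)$.
\item[(c)] If no row has weight one, then the all-one vector $\one$ is in $\K(H)$.
\end{itemize}
\end{lemma}

\begin{IEEEproof}
Part (a) is the triangle inequality applied to $v_i=-\sum_{j\in h\setminus\{i\}}v_j$. For (b), the left side of \eqref{cone} for $\max\{x,y\}$ equals that for $x$ or that for $y$, while the right side is at least as large as for either. Part (c) is immediate.
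\end{IEEEproof}

By (a), the cone of a matrix with fewer rows than columns is nontrivial. Part (a) alone cannot give a sublinear upper bound on $w(H)$, because a real null space may have constant distortion. It is part (b) that makes the difference: many null vectors, each with one large entry, can be placed on a single constant background. A background under one large entry was used in~\cite{ZSF} for codes of large dual distance.

\begin{theorem}\label{upper}
Let $H$ be a binary $m\times n$ matrix with $m<n$ and $n\ge2$. Then
\begin{equation}\label{eq:upper}
w(H)\,\le\,\frac{32\,n^2}{(n-m)\ln n}.
\end{equation}
\end{theorem}

\begin{IEEEproof}
Put $k=n-m$. If $k\le2\sqrt n$, the right side of \eqref{eq:upper} exceeds $n$ and there is nothing to prove. Otherwise
\[
\Lambda\,=\,\tfrac12\ln(k/2)\,\ge\,\tfrac14\ln n .
\]
If some row has weight one, delete this row and the column in its support. A pseudocodeword of the smaller matrix, extended by a zero, is a pseudocodeword of $H$. Repeating this step, we may assume that no row has weight one, that there are at most $n$ columns, and that the columns outnumber the rows by $k$.

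Let $\Pi$ be the orthogonal projection onto the real null space of $H$. Its diagonal entries lie in $[0,1]$ and their sum is at least $k$. Hence the set $G=\{i:\Pi_{ii}\ge k/(2n)\}$ has at least $k/2$ elements. For $i\in G$, let $v^i$ be the $i$-th column of $\Pi$ divided by $\Pi_{ii}$. Then
\[
Hv^i=0,\qquad v^i_i=1,\qquad \|v^i\|_2^2=1/\Pi_{ii}\le 2n/k .
\]
For $\tau\ge0$, define
\[
f_i(\tau)\,=\,\sum_j\max\{|v^i_j|-\tau,\,0\},
\]
and let $f(\tau)$ be the average of $f_i(\tau)$ over $i\in G$. Since $\int_0^\infty f_i(\tau)\,d\tau=\|v^i\|_2^2/2$, we have $\int_0^\infty f(\tau)\,d\tau\le n/k$. Now set $\tau_0=(k\Lambda)^{-1/2}$ and $\tau_1=(2\Lambda)^{-1/2}$, so that $\ln(\tau_1/\tau_0)=\Lambda$. There is a $\tau\in[\tau_0,\tau_1]$ with
\begin{equation}\label{gap}
f(\tau)\,\le\,\frac{n}{k\Lambda\tau},
\end{equation}
since otherwise the integral of $f$ over this interval would exceed $n/k$.

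Let $t=\lfloor k\Lambda\tau^2\rfloor$. As $1\le k\Lambda\tau^2\le k/2$, we have $k\Lambda\tau^2/2\le t\le|G|$. Let $S$ consist of $t$ indices $i\in G$ with the smallest values of $f_i(\tau)$, and put
\[
x\,=\,\max\Bigl\{\tau\one,\ \max_{i\in S}|v^i|\Bigr\}.
\]
By Lemma~\ref{closure}, $x$ is a pseudocodeword. Its entries on $S$ are at least $1$, so $\|x\|_2^2\ge t$. On the other hand, \eqref{gap} gives
\[
\|x\|_1\,\le\,\tau n+\sum_{i\in S}f_i(\tau)\,\le\,\tau n+t f(\tau)\,\le\,2\tau n .
\]
Therefore $w(x)\le4\tau^2n^2/t\le8n^2/(k\Lambda)$, and \eqref{eq:upper} follows.
\end{IEEEproof}

Solving \eqref{eq:upper} for $m$ gives a lower bound on the pseudo-redundancy in which the dimension of the code does not appear.

\begin{corollary}\label{redundancy}
Let $\C$ be a binary linear code of length $n\ge2$. Then
\[
\rho_G(\C)\,\ge\,n-\frac{32\,n^2}{d(\C)\ln n}.
\]
In particular, $\rho_G(\C)\ge n-O(n/\log n)$ for every asymptotically good sequence of codes.
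\end{corollary}

\section{Random Codes}

We now show that Theorem~\ref{upper} has the right order of magnitude. Its proof suggests what is needed. The vector $x$ was built at a scale $\tau$ which the matrix guards poorly, so a good matrix should divide its rows evenly among about $\log n$ scales. We also give some extra rows to the lightest scales.

\medskip
\noindent{\bf Construction A:} Fix $0<\gamma<1$, let $n$ be large, and put $J=\lceil\frac23\log n\rceil$. For each $j=8,9,\ldots,J$, the matrix $H$ has
\begin{equation}\label{mj}
m_j\,=\,\left\lceil\frac{\gamma n}{2}\Bigl(\frac1J+\frac1{j^2}\Bigr)\right\rceil
\end{equation}
rows of \emph{level} $j$. Each entry in a row of level $j$ equals $1$ with probability $2^j/n$, and all entries are independent.
\medskip

The number of rows is at most $\frac47\gamma n+J$, which is less than $\gamma n$ for large $n$. We will use repeatedly that $2^J\le2n^{2/3}$.

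Two properties of $H$ are needed. The first says that a small set of positions has many rows to itself. Let $u_j=n2^{-9j/8}$.

\begin{lemma}\label{isolate}
With probability $1-o(1)$, the following holds for all $8\le j\le J$ and all $S\subseteq U\subseteq[n]$ with $|U|\le u_j$. The number of rows of level $j$ that meet $U$ in exactly one position, this position being in $S$, is at least
\[
\frac{m_j2^j}{4n}\,|S|\,-\,3ju_j .
\]
\end{lemma}

\begin{IEEEproof}
Fix $j,S,U$, let $X$ be the number in question, and put $p=2^j/n$. Since $|U|p\le2^{-j/8}\le1/2$, a given row is counted with probability
\[
|S|\,p\,(1-p)^{|U|-1}\,\ge\,|S|\,p/2 .
\]
Thus $X$ is binomial with mean $\mu\ge m_j|S|p/2$. We have $\E e^{-X}\le e^{-(1-1/e)\mu}\le e^{-\mu/2}$, so Markov's inequality gives $\Pr\{X\le\mu/2-3ju_j\}\le e^{-3ju_j}$.

With $z=u_j/n$, the number of pairs $(S,U)$ is at most
\[
\sum_{U\subseteq[n]}2^{|U|}z^{|U|-u_j}\,=\,z^{-u_j}(1+2z)^n\,\le\,e^{2ju_j}.
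\]
Hence level $j$ fails with probability at most $e^{-ju_j}$. As $u_j\ge n^{1/4}/3$, the sum of these probabilities over $j$ is $o(1)$.
\end{IEEEproof}

The second property limits the number of ones in every submatrix. For a set $R$ of rows and a set $T\subseteq[n]$, let $N(R,T)=\sum_{h\in R}|h\cap T|$. Let $\lambda(R)$ be the sum of $2^j$ over the rows of $R$, where $j$ is the level of the row. Finally, put $A(j)=\lceil3j/4\rceil$.

\begin{lemma}\label{discrepancy}
With probability $1-o(1)$, for all integers $0\le a\le A(J)$ and all $R$ and $T$,
\[
N(R,T)\,\le\,\frac{2|T|\lambda(R)}{n}+2a\bigl(|R|+|T|\bigr)+3n2^{-3a/2}.
\]
\end{lemma}

\begin{IEEEproof}
Fix $a$ and put $z=2^{-3a/2}$. For given $R$ and $T$, the quantity $N(R,T)$ is a sum of independent Bernoulli variables, with mean $\mu=|T|\lambda(R)/n$. Hence $\E e^{N(R,T)}\le e^{(e-1)\mu}\le e^{2\mu}$. Since $e^{-2a}\le z$, Markov's inequality shows that the claimed bound fails with probability at most $z^{|R|+|T|}e^{-3nz}$. There are at most $n$ rows, so the sum over all $R$ and $T$ is at most $(1+z)^{2n}e^{-3nz}\le e^{-nz}$. As $nz\ge n^{1/4}/5$ for $a\le A(J)$, the sum over $a$ is $o(1)$.
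\end{IEEEproof}

The rest of the argument is deterministic. We split a pseudocodeword into dyadic classes and apply the two lemmas to these classes, in the manner of Kahn and Szemer\'edi~\cite{FKS}. It is convenient to normalize in the $\ell_{3/2}$ norm, which forces the sizes of the classes to decay at a summable rate.

\begin{proposition}\label{tail}
Suppose that $H$ satisfies the conclusions of Lemmas \ref{isolate} and~\ref{discrepancy}. Let $x\in\K(H)$ with $\sum_ix_i^{3/2}=n$. Then
\begin{equation}\label{eq:tail}
\sum_{i:\,x_i>2^{13}}x_i^2\left(\frac1J+\frac1{(\log x_i)^2}\right)\,\le\,\frac{2^{24}n}{\gamma}.
\end{equation}
\end{proposition}

\begin{IEEEproof}
All entries of $x$ are at most $n^{2/3}\le2^J$. Partition $[n]$ into $T_0=\{i:x_i\le1\}$ and the classes $T_a=\{i:2^{a-1}<x_i\le2^a\}$ for $1\le a\le J$. The normalization implies $\|x\|_1\le n$, and therefore
\begin{equation}\label{classes}
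\sum_a2^a|T_a|\le3n,\qquad |T_a|\le3n2^{-3a/2}.
\end{equation}
For $8\le j\le J-6$, let $U_j=\{i:x_i>2^{3j/4}\}$. Then $|U_j|\le u_j$ and $T_{j+6}\subseteq U_j$. Let $R_j$ be the set of rows of level $j$ that meet $U_j$ in exactly one position, this position being in $T_{j+6}$. Let $R$ be the union of the sets $R_j$, and put
\[
\lambda\,=\,\lambda(R)\,=\,\sum_j2^j|R_j| .
\]

We first bound $\lambda$ from above. A row $h\in R_j$ contains one entry of $x$ larger than $2^{j+5}$, and its other positions lie in classes $T_a$ with $a\le A(j)$. Hence \eqref{cone} gives
\[
32\cdot2^j\,\le\,\sum_{a=0}^{A(j)}2^a\,|h\cap T_a| .
\]
Let $R^{(a)}$ be the union of those $R_j$ for which $A(j)\ge a$. Summing over all $h\in R$, and then applying Lemma~\ref{discrepancy}, we obtain
\begin{align*}
32\lambda\,&\le\sum_{a=0}^{A(J)}2^aN\bigl(R^{(a)},T_a\bigr)\\
&\le\frac{2\lambda}{n}\sum_a2^a|T_a|\,+\sum_a2a\,2^a|R^{(a)}|\\
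&\qquad+\sum_a2^a\bigl(2a|T_a|+3n2^{-3a/2}\bigr).
\end{align*}
By \eqref{classes}, the first of these three terms is at most $6\lambda$, and the third is at most
\[
n\sum_{a\ge0}(6a+3)2^{-a/2}\,\le\,60n .
\]
A row in $R_j$ contributes to the second term the amount
\[
\sum_{a=0}^{A(j)}2a\,2^a\,\le\,4j\,2^{3j/4+3/4}\,\le\,15\cdot2^j,
\]
because $j2^{-j/4}\le2.2$ for all $j$. The second term is thus at most $15\lambda$. Altogether $32\lambda\le21\lambda+60n$, so that $\lambda\le6n$.

Next, we bound $\lambda$ from below. Lemma~\ref{isolate}, applied with $S=T_{j+6}$ and $U=U_j$, shows that
\[
2^j|R_j|\,\ge\,\frac{m_j}{4n}\,4^j|T_{j+6}|-3nj2^{-j/8}.
\]
We sum this over $8\le j\le J-6$. Using \eqref{mj}, the bound $\lambda\le6n$, and $\sum_jj2^{-j/8}\le134$, we find
\[
\frac\gamma8\sum_{j=8}^{J-6}\Bigl(\frac1J+\frac1{j^2}\Bigr)4^j|T_{j+6}|\,\le\,408\,n .
\]
Every position with $x_i>2^{13}$ lies in one of these classes $T_{j+6}$, where $x_i^2\le2^{12}4^j$ and $j\le\log x_i$. Since $8\cdot408\le2^{12}$, this proves \eqref{eq:tail}.
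\end{IEEEproof}

The two terms in \eqref{eq:tail} serve different purposes: the first bounds $\|x\|_2$ from above, and the second bounds $\|x\|_1$ from below.

\begin{theorem}\label{lower}
For every $0<\gamma<1$, there are positive constants $b$ and $c$ such that, with probability $1-o(1)$, the matrix $H$ of Construction~A satisfies
\[
w(H)\,\ge\,\frac{c\,n}{\log n}
\]
and
\begin{equation}\label{threehalves}
\|x\|_{3/2}\,\le\,2\sqrt b\,n^{-1/3}\|x\|_1\qquad\text{for all }x\in\K(H).
\end{equation}
\end{theorem}

\begin{IEEEproof}
Suppose that the conclusions of both lemmas hold, and scale a nonzero $x\in\K(H)$ so that $\sum_ix_i^{3/2}=n$. By \eqref{eq:tail},
\begin{equation}\label{two}
\|x\|_2^2\,\le\,2^{26}n+2^{24}Jn/\gamma .
\end{equation}
Choose $b=b(\gamma)\ge2^{13}$ so that $\sqrt y\ge2^{25}(\log y)^2/\gamma$ for all $y\ge b$. Then \eqref{eq:tail} also gives
\[
\sum_{i:\,x_i>b}x_i^{3/2}\,\le\,\frac{\gamma}{2^{25}}\sum_{i:\,x_i>b}\frac{x_i^2}{(\log x_i)^2}\,\le\,\frac n2 .
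\]
The remaining entries therefore contribute at least $n/2$ to $\sum_ix_i^{3/2}$. Each of them is at most $b$, so $\|x\|_1\ge n/(2\sqrt b)$. This is \eqref{threehalves}, and together with \eqref{two} it yields the bound on $w(H)$.
\end{IEEEproof}

Theorems \ref{upper} and~\ref{lower} together establish \eqref{main}.

\section{Linear Programming Decoding}

Suppose that the code defined by $H$ is used with antipodal signals and Gaussian noise of variance $\sigma^2$. The error probability of the LP decoder does not depend on the codeword sent~\cite{FWK}. For the zero codeword, the received vector is $y=\one+\sigma z$, where $z$ is a standard Gaussian vector. Decoding succeeds if and only if $\langle y,x\rangle>0$ for all nonzero $x\in\K(H)$, with ties counted as failures~\cite{FWK,VK}. Let $P_H(\sigma)$ denote the probability of failure.

In general, $w(H)$ gives only a lower bound on $P_H(\sigma)$. For Construction~A, it gives an upper bound as well. We derive this from Gaussian concentration, which was applied to maximum-likelihood decoding by Tillich and Z\'emor~\cite{TZ}.

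\begin{theorem}\label{error}
For every $0<\gamma<1$, there is a $\sigma_0>0$ such that for each fixed $0<\sigma\le\sigma_0$,
\[
\min_HP_H(\sigma)\,=\,\exp\bigl(-\Theta(n/\log n)\bigr),
\]
where the minimum is over all binary matrices with $n$ columns and at most $\gamma n$ rows. The lower bound on $P_H(\sigma)$ holds for every fixed $\sigma>0$.
\end{theorem}

\begin{IEEEproof}
Let $x$ attain $w(H)$. The event $\langle y,x\rangle\le0$ has probability $Q(\sqrt{w(H)}/\sigma)$, where $Q$ is the Gaussian tail function. The lower bound now follows from Theorem~\ref{upper}.

For the upper bound, take $H$ as in Theorem~\ref{lower} and define
\[
F(z)\,=\,\max\bigl\{-\langle z,x\rangle\,:\,x\in\K(H),\ \|x\|_1=1\bigr\}.
\]
Decoding fails if and only if $F(z)\ge1/\sigma$. By H\"older's inequality and \eqref{threehalves},
\[
\E F\,\le\,2\sqrt b\,n^{-1/3}\,\E\|z\|_3\,\le\,2\sqrt b\,\bigl(\E|z_1|^3\bigr)^{1/3}\le\,3\sqrt b .
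\]
Moreover, $F$ is Lipschitz in the Euclidean norm with constant $L=w(H)^{-1/2}$. Every such function satisfies $\Pr\{F\ge\E F+\theta\}\le\exp(-\theta^2/2L^2)$ for $\theta>0$ \cite[Theorem~5.6]{BLM}. Put $\sigma_0=1/(6\sqrt b)$ and $\theta=1/(2\sigma)$. Then $P_H(\sigma)\le\exp(-w(H)/8\sigma^2)$ for all $\sigma\le\sigma_0$.
\end{IEEEproof}

Theorem~\ref{error} concerns the decoder that is given the true log-likelihood ratios. Clipping these ratios changes the decoder, and can restore an exponential decay~\cite{FKV}.

\section{Explicit Codes}

We now remove the randomness, at the cost of a polylogarithmic factor. Throughout this section, $n\ge4$ and $\ell=\lceil\log n\rceil$. We rely on the dispersers of Ta-Shma, Umans, and Zuckerman~\cite{TUZ}. For inputs of $\ell$ bits, every min-entropy, and error $1/2$, these have seed length $O(\log\ell)$ and entropy loss $O(\log\ell)$. Associating with each output the set of inputs that can be mapped to it, we may state their result as follows.

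\begin{theorem}[\cite{TUZ}]\label{disperser}
There is an absolute constant $\kappa\ge1$ with the following property. Given $n\ge4$ and a power of two $t\le n$, one can construct, deterministically and in time $n^{O(1)}$, subsets $Z_1,Z_2,\ldots,Z_B$ of $[n]$ such that, with $D=\ell^\kappa$:
\begin{itemize}
\item[(i)] every position lies in at most $D$ of the subsets;
\item[(ii)] $B\ge t/D$;
\item[(iii)] every set of $t$ positions meets at least $B/2$ of the subsets.
\end{itemize}
\end{theorem}

We call these subsets the \emph{buckets} of scale $t$. Note that (i) and (iii) imply $B\le2tD$. Inside each bucket we place the polynomial matrix of Kautz and Singleton~\cite{KS}, known in compressed sensing through the work of DeVore~\cite{DeVore}.

\medskip
\noindent{\bf Construction B:} Given $1\le m<n$, put $M=m/(\ell+1)$. For each power of two $t\le n$, form the $B$ buckets of scale $t$. If $B>M/4$, this scale contributes no rows. Otherwise, use Bertrand's postulate to choose a prime $q$ with
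\begin{equation}\label{prime}
\tfrac12\sqrt{M/B}\,\le\,q\,\le\,\sqrt{M/B}.
\end{equation}
Assign to the positions $i\in[n]$ distinct polynomials $g_i$ over $\mathbb{F}_q$ of degree less than $\ell$, which is possible since $q^\ell\ge n$. For each bucket $Z$ and all $\alpha,\beta\in\mathbb{F}_q$, include in $H$ the row
\begin{equation}\label{row}
\{\,i\in Z\,:\,g_i(\alpha)=\beta\,\}.
\end{equation}
\medskip

There are at most $\ell+1$ scales, and each contributes at most $M$ rows by \eqref{prime}. Thus $H$ has at most $m$ rows, and it is constructed in time $n^{O(1)}$. Let $x^*_t$ denote the $t$-th largest entry of a vector $x$.

\begin{lemma}\label{rank}
Let $H$ be the matrix of Construction~B. For all $x\in\K(H)$ and all powers of two $t\le n$,
\[
x^*_t\,\le\,\frac{4\ell D^{3/2}}{\sqrt{Mt}}\,\|x\|_1 .
\]
\end{lemma}

\begin{IEEEproof}
We distinguish the scales that contribute rows from those that do not.

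\smallskip
\noindent{\bf Case 1:} $B\le M/4$. Let $Z$ be a bucket of scale $t$, and let $i\in Z$. Among the rows \eqref{row} belonging to $Z$, exactly $q$ contain $i$. Any other position lies in at most $\ell-1$ of these $q$ rows, since two distinct polynomials of degree less than $\ell$ agree in at most $\ell-1$ points. Adding the $q$ inequalities \eqref{cone}, we get
\begin{equation}\label{local}
q\,x_i\,\le\,\ell\sum_{j\in Z}x_j\qquad\text{for all }i\in Z .
\end{equation}
By (iii), at least $B/2$ buckets contain a position with $x_i\ge x^*_t$. Summing \eqref{local} over these buckets and using (i) gives
\[
\tfrac12Bq\,x^*_t\,\le\,\ell D\|x\|_1 .
\]
By \eqref{prime} and (ii), $Bq\ge\frac12\sqrt{MB}\ge\frac12\sqrt{Mt/D}$, and the claim follows.

\smallskip
\noindent{\bf Case 2:} $B>M/4$. Since $B\le2tD$, we have $t>M/(8D)$. Hence
\[
x^*_t\,\le\,\frac{\|x\|_1}{t}\,\le\,\frac{\sqrt{8D}}{\sqrt{Mt}}\,\|x\|_1 ,
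\]
which is stronger than the claim.
\end{IEEEproof}

\begin{theorem}\label{explicit}
For all $n\ge4$ and $1\le m<n$, Construction~B produces in deterministic polynomial time a binary matrix $H$ with $n$ columns, at most $m$ rows, and
\[
w(H)\,\ge\,\frac{m}{16\,\ell^{\,3\kappa+2}(\ell+1)^2}\,=\,\frac{m}{(\log n)^{O(1)}}.
\]
\end{theorem}

\begin{IEEEproof}
Let $x\in\K(H)$. For each power of two $t\le n$, the entries of ranks $t,t+1,\ldots,2t-1$ are at most $x^*_t$. Summing over the scales and applying Lemma~\ref{rank}, we obtain
\[
\|x\|_2^2\,\le\,\sum_t t\,(x^*_t)^2\,\le\,(\ell+1)\,\frac{16\,\ell^2D^3}{M}\,\|x\|_1^2 .
\]
Now substitute $M=m/(\ell+1)$ and $D=\ell^\kappa$.
\end{IEEEproof}

Since $w(H)\le d(\C)\le m+1$, this is optimal for every $m$ up to the polylogarithmic factor.

The pattern of Construction~B, with one family of buckets for each scale and a small matrix in each bucket, has several precedents. Indyk~\cite{Indyk02} used the same dispersers to build selective families, which in the language of~\cite{SV} are matrices with stopping distance $m/(\log n)^{O(1)}$. Random matrices of this general form appear in~\cite{GSTV}. The explicit constructions of Indyk~\cite{Indyk07} and of Guruswami, Lee, and Razborov~\cite{GLR} also combine buckets with incoherent matrices. They pass $\ell_2$ mass from one scale to the next, so that the losses of $\Theta(\log\log n)$ stages multiply. Here, \eqref{local} compares each scale directly with $\|x\|_1$. The losses then add, and it suffices that the large entries meet many buckets, even if they are distributed among them very unevenly.

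\section{Euclidean Sections}

The \emph{distortion} of a subspace $X\subseteq\R^n$ is the largest value $\Delta(X)$ of $\sqrt n\,\|v\|_2/\|v\|_1$ over all nonzero $v\in X$. By theorems of Kashin~\cite{Kashin} and of Garnaev and Gluskin~\cite{GG}, the smallest distortion of a subspace of codimension $m$ is of the order of
\[
\min\Bigl\{\sqrt n,\ \sqrt{(n/m)\log(2n/m)}\Bigr\}.
\]
The explicit subspaces of~\cite{GLR} have codimension at most $m$ and distortion $\bigl((n/m)\log\log n\bigr)^{O(\log\log n)}$. Construction~B comes within a polylogarithmic factor of the optimum.

\begin{theorem}\label{sections}
For all $n\ge4$ and $1\le m<n$, one can construct in deterministic polynomial time a subspace $X\subseteq\R^n$ with $\dim X\ge n-m$ and
\[
\Delta(X)\,\le\,\sqrt{n/m}\;(\log n)^{O(1)}.
\]
In particular, there are explicit subspaces of dimension $(1-o(1))n$ and distortion $(\log n)^{O(1)}$.
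\end{theorem}

\begin{IEEEproof}
Let $X$ be the real null space of the matrix $H$ in Theorem~\ref{explicit}. By Lemma~\ref{closure}(a),
\begin{equation}\label{width}
\|v\|_2\,\le\,\|v\|_1/\sqrt{w(H)}\qquad\text{for all }v\in X .
\end{equation}
Hence $\Delta(X)\le\sqrt{n/w(H)}$. For the last claim, take $m=\lceil n/\log n\rceil$.
\end{IEEEproof}

An inequality of the form \eqref{width} is known to imply sparse recovery by $\ell_1$ minimization~\cite{KT,DSV}. We include the short argument. For $u\in\R^n$, let $e_k(u)$ be the $\ell_1$ norm of what remains of $u$ when its $k$ entries of largest magnitude are removed.

\begin{corollary}\label{sensing}
For all $n\ge4$ and $1\le k\le n$, one can construct in deterministic polynomial time a binary matrix $H$ with $n$ columns and at most $k(\log n)^{O(1)}$ rows with the following property. For every $u\in\R^n$, every vector $\hat u$ of least $\ell_1$ norm subject to $H\hat u=Hu$ satisfies
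\[
\|u-\hat u\|_2\,\le\,e_k(u)/\sqrt k .
\]
\end{corollary}

\begin{IEEEproof}
Choose $m=k(\log n)^{O(1)}$ so that the bound in Theorem~\ref{explicit} is at least $16k$. If $m\ge n$, use the identity matrix instead. Otherwise, put $v=u-\hat u$, and let $S$ index the $k$ entries of $u$ of largest magnitude. By \eqref{width},
\[
\|v_S\|_1\,\le\,\sqrt k\,\|v\|_2\,\le\,\|v\|_1/4 .
\]
The inequality $\|\hat u\|_1\le\|u\|_1$ and the triangle inequality give $\|v_{[n]\setminus S}\|_1\le\|v_S\|_1+2e_k(u)$. Hence
\[
\|v\|_1\,\le\,2\|v_S\|_1+2e_k(u)\,\le\,\|v\|_1/2+2e_k(u),
\]
so that $\|v\|_1\le4e_k(u)$. A second application of \eqref{width} completes the proof.
\end{IEEEproof}

For comparison, explicit matrices based on coherence or on the restricted isometry property have nearly $k^2$ rows or more~\cite{DeVore,BDFKK}. Explicit lossless expanders give the $\ell_1/\ell_1$ guarantee with $k\,2^{(\log\log n)^{O(1)}}$ rows, or with $k^{1+\varepsilon}(\log n)^{O(1)}$ rows for any fixed $\varepsilon>0$ \cite{BGIKS,GUV}. We do not claim that our matrices have the restricted isometry property.

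\section{Discussion and Open Problems}

Schwartz and Vardy~\cite{SV} suggested that the stopping redundancy might remain the relevant measure beyond the erasure channel. Our results show how far the Gaussian channel departs from this picture. An arbitrarily small fraction of $n$ checks suffices for a linear stopping distance. No fixed fraction below one suffices for a linear pseudo-weight, and the loss is exactly of order $\log n$.

The constants in Sections II and III are poor, and the results are of asymptotic interest only. Does $W(\gamma n,n)\log n/n$ tend to a limit? What is the order of $W(m,n)$ when $m=o(n)$? Theorem~\ref{explicit} answers the second question only up to a polylogarithmic factor. Construction~A uses rows of weight up to about $n^{2/3}$, and we do not know how light the rows can be if \eqref{main} is to be attained. Our results also say nothing about the error probability of sum-product decoding.

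The exponent in Theorem~\ref{explicit} depends on the degree of the dispersers, and we have made no attempt to compute it. An explicit matrix attaining \eqref{main} would give an explicit section of proportional dimension and distortion $O(\sqrt{\log n})$. By Theorem~\ref{upper}, this is the most that can be proved through \eqref{width}. Explicit sections of proportional dimension and constant distortion remain out of reach here: they require an argument that uses more about a null vector than the inequalities \eqref{cone}.

\begin{thebibliography}{99}

\bibitem{BGIKS} R. Berinde, A. Gilbert, P. Indyk, H. Karloff, and M. Strauss, ``Combining geometry and combinatorics: A unified approach to sparse signal recovery,'' in \emph{Proc. 46th Allerton Conf.}, 2008.

\bibitem{BLM} S. Boucheron, G. Lugosi, and P. Massart, \emph{Concentration Inequalities}. Oxford Univ. Press, 2013.

\bibitem{BDFKK} J. Bourgain, S. Dilworth, K. Ford, S. Konyagin, and D. Kutzarova, ``Explicit constructions of RIP matrices and related problems,'' \emph{Duke Math. J.}, vol.~159, 2011.

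\bibitem{DeVore} R. A. DeVore, ``Deterministic constructions of compressed sensing matrices,'' \emph{J. Complexity}, vol.~23, 2007.

\bibitem{DPTRU} C. Di, D. Proietti, I. E. Telatar, T. J. Richardson, and R. L. Urbanke, ``Finite-length analysis of low-density parity-check codes on the binary erasure channel,'' \emph{IEEE Trans. Inf. Theory}, vol.~48, 2002.

\bibitem{DSV} A. G. Dimakis, R. Smarandache, and P. O. Vontobel, ``LDPC codes for compressed sensing,'' \emph{IEEE Trans. Inf. Theory}, vol.~58, 2012.

\bibitem{FKV} J. Feldman, R. Koetter, and P. O. Vontobel, ``The benefit of thresholding in LP decoding of LDPC codes,'' in \emph{Proc. IEEE ISIT}, 2005.

\bibitem{FMSSW} J. Feldman, T. Malkin, R. A. Servedio, C. Stein, and M. J. Wainwright, ``LP decoding corrects a constant fraction of errors,'' \emph{IEEE Trans. Inf. Theory}, vol.~53, 2007.

\bibitem{FWK} J. Feldman, M. J. Wainwright, and D. R. Karger, ``Using linear programming to decode binary linear codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~51, 2005.

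\bibitem{FLM} T. Figiel, J. Lindenstrauss, and V. D. Milman, ``The dimension of almost spherical sections of convex bodies,'' \emph{Acta Math.}, vol.~139, 1977.

\bibitem{FKKR} G. D. Forney, Jr., R. Koetter, F. R. Kschischang, and A. Reznik, ``On the effective weights of pseudocodewords for codes defined on graphs with cycles,'' in \emph{Codes, Systems, and Graphical Models}. Springer, 2001.

\bibitem{FKS} J. Friedman, J. Kahn, and E. Szemer\'edi, ``On the second eigenvalue in random regular graphs,'' in \emph{Proc. ACM STOC}, 1989.

\bibitem{GG} A. Yu. Garnaev and E. D. Gluskin, ``On widths of the Euclidean ball,'' \emph{Dokl. Akad. Nauk SSSR}, vol.~277, 1984.

\bibitem{GSTV} A. C. Gilbert, M. J. Strauss, J. A. Tropp, and R. Vershynin, ``One sketch for all: Fast algorithms for compressed sensing,'' in \emph{Proc. ACM STOC}, 2007.

\bibitem{GLR} V. Guruswami, J. R. Lee, and A. Razborov, ``Almost Euclidean subspaces of $\ell_1^N$ via expander codes,'' \emph{Combinatorica}, vol.~30, 2010.

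\bibitem{GUV} V. Guruswami, C. Umans, and S. Vadhan, ``Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes,'' \emph{J. ACM}, vol.~56, 2009.

\bibitem{Indyk02} P. Indyk, ``Explicit constructions of selectors and related combinatorial structures, with applications,'' in \emph{Proc. ACM-SIAM SODA}, 2002.

\bibitem{Indyk07} P. Indyk, ``Uncertainty principles, extractors, and explicit embeddings of $\ell_2$ into $\ell_1$,'' in \emph{Proc. ACM STOC}, 2007.

\bibitem{Kashin} B. S. Kashin, ``The widths of certain finite-dimensional sets and classes of smooth functions,'' \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, vol.~41, 1977.

\bibitem{KT} B. S. Kashin and V. N. Temlyakov, ``A remark on compressed sensing,'' \emph{Math. Notes}, vol.~82, 2007.

\bibitem{KS} W. H. Kautz and R. C. Singleton, ``Nonrandom binary superimposed codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~10, 1964.

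\bibitem{KSR} C. Kelley, D. Sridhara, and J. Rosenthal, ``Tree-based construction of LDPC codes having good pseudocodeword weights,'' arXiv:cs/0510009.

\bibitem{KV} R. Koetter and P. O. Vontobel, ``Graph covers and iterative decoding of finite-length codes,'' in \emph{Proc. 3rd Int. Symp. Turbo Codes}, 2003.

\bibitem{OVZ} A. Orlitsky, K. Viswanathan, and J. Zhang, ``Stopping set distribution of LDPC code ensembles,'' \emph{IEEE Trans. Inf. Theory}, vol.~51, 2005.

\bibitem{SV} M. Schwartz and A. Vardy, ``On the stopping distance and the stopping redundancy of codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~52, 2006.

\bibitem{TUZ} A. Ta-Shma, C. Umans, and D. Zuckerman, ``Lossless condensers, unbalanced expanders, and extractors,'' \emph{Combinatorica}, vol.~27, 2007.

\bibitem{TZ} J.-P. Tillich and G. Z\'emor, ``The Gaussian isoperimetric inequality and decoding error probabilities for the Gaussian channel,'' \emph{IEEE Trans. Inf. Theory}, vol.~50, 2004.

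\bibitem{VK} P. O. Vontobel and R. Koetter, ``Graph-cover decoding and finite-length analysis of message-passing iterative decoding of LDPC codes,'' arXiv:cs/0512078.

\bibitem{Wiberg} N. Wiberg, \emph{Codes and Decoding on General Graphs}, Ph.D. dissertation, Link\"oping Univ., 1996.

\bibitem{ZSF} J. Zumbr\"agel, V. Skachek, and M. F. Flanagan, ``On the pseudocodeword redundancy of binary linear codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~58, 2012.

\end{thebibliography}

\end{document}
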